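\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\pp}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cE}{\mathcal E}
\newcommand{\sd}{\mathsf d}
\newcommand{\Xb}{\overline X}
\newcommand{\Eb}{\overline E}
\newcommand{\Sb}{\overline S}

\begin{document}

\title{Algebraicity and classification of instantons on Tian-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the complement of a smooth divisor with ample normal bundle in a compact K\"ahler manifold, equipped with a K\"ahler metric asymptotic to the Calabi ansatz. We consider Hermitian-Yang-Mills connections on $X$ which have finite energy if $\dim X=2$, and whose curvature decays at the natural rate of the ansatz if $\dim X\geq3$. We prove that every such connection comes from a vector bundle on the compactification, filtered along the divisor by a rational holonomy weight and a real mass. This gives a bijection with polystable filtered bundles. In particular it classifies all finite energy unitary instantons on every $\mathrm{ALH}^*$ gravitational instanton.
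\end{abstract}

\maketitle

\section{Introduction}

The Donaldson-Uhlenbeck-Yau theorem \cite{D85,UY} classifies the Hermitian-Yang-Mills (HYM) connections on a compact K\"ahler manifold by polystable bundles. On a non-compact manifold such a classification has two halves. One has to construct connections from algebraic data on a compactification. One also has to show that every connection with a natural curvature condition arises in this way, although it comes with no extension, no limit at infinity and no reference metric. For the Calabi-Yau metrics of Tian and Yau \cite{TY}, Zhang \cite{Z} proved a theorem of the first kind for bundles which are polystable on the divisor at infinity. In this paper we prove the whole classification.

Let $\Xb$ be a compact connected K\"ahler manifold of dimension $n\geq2$, let $D$ be a smooth connected divisor with ample normal bundle $N_D$, and put $X=\Xb\setminus D$ and $\sd=D^n$. Fix a hermitian metric on $\mathcal O(D)$ whose curvature restricts to a K\"ahler form $\omega_D\in2\pi c_1(N_D)$ on $D$. If $S_D$ is a defining section, set
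\[
t=-\log|S_D|^2,\qquad z=t^{1/n}\qquad\text{near }D .
\]

\begin{assumption}\label{ass}
$\omega$ is a K\"ahler form on $X$, and $\omega-\frac n{n+1}i\partial\pp\,t^{(n+1)/n}$ and all its covariant derivatives decay faster than every power of $t$.
\end{assumption}

The Tian-Yau metrics and their generalizations in \cite{HSVZ2} satisfy this. The distance to a base point is comparable to $z^{(n+1)/2}$. Let $[\omega_0]\in H^2(\Xb,\mathbb R)$ be the unique class which restricts to $[\omega]$ on $X$ and to zero on $D$.

\begin{definition}
An \emph{instanton} is a hermitian holomorphic bundle $(E,H)$ on $X$ with $\Lambda_\omega F_H=0$, such that $F_H\in L^2$ if $n=2$, and $|F_H|=O(z^{-1})$ if $n\geq3$.
\end{definition}

The rate $z^{-1}$ is that of a connection pulled back from $D$, and that of the Riemann tensor when $D$ is not flat. Next we describe the algebraic side. Slopes on $D$ are taken with respect to $c_1(N_D)$. We say that a bundle on $D$ has \emph{type $\alpha$} if it is a successive extension of stable vector bundles of slope $\alpha\sd$. On a curve this means semistable of slope $\alpha\sd$.

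\begin{definition}
A \emph{filtered bundle} $\cE$ is a holomorphic bundle $\Eb$ on $\Xb$ with an increasing filtration of $\Eb|_D$ by holomorphic subbundles, indexed by weights $(\alpha,c)\in[0,1)\times\mathbb R$ in the lexicographic order. Morphisms are bundle maps preserving the filtrations. We call $\cE$ \emph{good} if each graded piece $V_{\alpha,c}$ has type $\alpha$.

A local holomorphic frame of $\Eb$ is \emph{adapted} if it is compatible with the filtration on $D$. Its members then have weights $(\alpha_j,c_j)$. A metric $H$ on $\Eb|_X$ is \emph{adapted} if, in adapted frames,
\begin{equation}\label{adapted}
\diag\big(e^{\alpha_jt+c_jz-o(z)}\big)\leq H\leq\diag\big(e^{\alpha_jt+c_jz+o(z)}\big).
\end{equation}
\end{definition}

We call $c$ the \emph{mass}. Let $\Sb\subset\Eb$ be a saturated subsheaf. At a general point of $D$ it is spanned by part of an adapted frame. Let $(\alpha(\Sb),c(\Sb))$ be the sum of the weights of that part, and put
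\begin{align*}
\deg_1\Sb&=c_1(\Sb)\cdot D^{n-1}-\sd\,\alpha(\Sb),\\
\deg_2\Sb&=c_1(\Sb)\cdot[\omega_0]^{n-1}-\tfrac1n(2\pi)^{n-1}\sd\,c(\Sb).
\end{align*}
If $\cE$ is good, then $\deg_1\Eb=0$.

\begin{definition}
A good filtered bundle is \emph{stable} if $\deg_2\Eb=0$ and $(\deg_1\Sb,\deg_2\Sb)<(0,0)$ lexicographically for every saturated subsheaf $0\neq\Sb\neq\Eb$. It is \emph{polystable} if it is a direct sum of stable ones.
\end{definition}

If there is only one weight, the inequality is the $(c_1(D),[\omega_0])$-stability introduced in \cite{Z}. Our main result is the following.

\begin{theorem}\label{main}
Suppose $\omega$ satisfies Assumption \ref{ass}.
\begin{enumerate}
\item Every instanton $(E,H)$ extends uniquely to a filtered bundle $\cE$ to which $H$ is adapted. This filtered bundle is good and polystable.
\item Every polystable good filtered bundle arises from an instanton.
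\item The parallel homomorphisms between two instantons are exactly the morphisms between their filtered bundles.
\end{enumerate}
Hence instantons up to unitary gauge correspond bijectively to polystable good filtered bundles up to isomorphism, and irreducible instantons correspond to stable ones.
\end{theorem}

Since $D$ is nef and big, $\Xb$ is projective, so these objects are algebraic. Gravitational instantons fall into six families \cite{SZ}. By \cite{HSVZ2}, every member of the $\mathrm{ALH}^*$ family is, in a suitable complex structure, the complement of a smooth anticanonical curve in a weak del Pezzo surface, and its metric satisfies Assumption \ref{ass}.

\begin{corollary}\label{cor}
Let $n=2$; for example, let $X$ be any $\mathrm{ALH}^*$ gravitational instanton. The gauge classes of finite energy anti-self-dual unitary connections on $X$ correspond bijectively to polystable filtered bundles with $V_{\alpha,c}$ semistable of slope $\alpha D^2$. The energy of such a connection is
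\begin{equation}\label{energy}
\int_X\tr F\wedge F=8\pi^2\Big(c_2(\Eb)-\tfrac12c_1(\Eb)^2+\tfrac12D^2\sum_j\alpha_j^2\Big),
\end{equation}
and the energy outside the ball of radius $R$ is $O(R^{-4/3})$.
\end{corollary}

The main work is part (1). The end of $X$ is fibred by circles whose length tends to zero, so small energy does not give the curvature bound we need. We first prove that the holonomy around the circles converges. For $n=2$ we then get the bound from a Chern-Simons inequality with a sharp constant. A Lyapunov-Perron argument extends the bundle across $D$ and produces the weights $\alpha$. After this the metric is circle invariant up to a rapidly decaying error. Its logarithmic derivative in $z$ solves a linear elliptic equation, and the eigenvalues of this derivative converge to the masses. The Lyapunov-Perron argument, used a second time, shows that the mass filtration is holomorphic.

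The closest earlier work is \cite{Z}. It starts from a bundle on $\Xb$ which is polystable on $D$, and finds projectively HYM metrics at bounded distance from a conformally smooth one. It allows a wider class of asymptotic models than ours. Our proof of part (2) follows its use of the method of Simpson \cite{Si} and Mochizuki \cite{Mo20}, with a logarithmic barrier in place of the uniform estimate. Classifications of finite energy instantons are known for other ends, among them conical ones \cite{D84,Ba}, cylindrical ones \cite{Guo,Ow}, and $T^2\times\mathbb C$ \cite{BJ,Mo14}. See \cite{Bi} for parabolic bundles on compact surfaces, and \cite{CLS} for asymptotics on multi-Taub-NUT spaces under a genericity assumption on the holonomy. We make no such assumption. Linear elliptic theory on Tian-Yau spaces is developed in \cite{MZ}. The masses are analogous to the parabolic weights at infinity of doubly periodic monopoles \cite{Mo19}. Chern-Simons differential inequalities are a standard tool on cylindrical ends \cite{MMR}, and Lemma \ref{Phi} is a three circle argument of the kind used in \cite{CS}.

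Section \ref{s:geom} describes the geometry of $\omega$, and Section \ref{s:filt} treats filtered bundles. Sections \ref{s:hol} and \ref{s:ext} construct the filtered bundle of an instanton. Section \ref{s:exist} constructs the instanton of a stable filtered bundle. The proof is completed in Section \ref{s:proof}, and Section \ref{s:disc} contains examples.

\subsection*{Notations and conventions}
\begin{itemize}
\item $i=\sqrt{-1}$, $\Theta=iF$, $\Delta=\Lambda_\omega i\partial\pp$, and $m=(n-1)/n$.
\item $X_R=\{z\leq R\}$. Integrals of functions on $X$ are taken against $\omega^n$.
\item A tensor is \emph{negligible} if it and all its covariant derivatives decay faster than every power of $t$. We write $\equiv$ for equality up to negligible terms.
\item We use the $\varepsilon$-regularity theorem \cite{U,Na}: on a small ball $B_r$ of bounded geometry, a Yang-Mills connection with $r^{4-2n}\int_{B_r}|F|^2\leq\varepsilon_0$ satisfies $\sup_{B_{r/4}}|F|^2\leq Cr^{-2n}\int_{B_r}|F|^2$, with corresponding bounds on all derivatives.
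\end{itemize}

\section{On the asymptotic geometry of $\omega$}\label{s:geom}

Let $p:N_D\to D$ be the projection. As in \cite[Section 2]{Z}, identify neighborhoods of $D$ in $N_D$ and $\Xb$ by a diffeomorphism which fixes $D$, has complex linear differential along $D$, and induces the identity on $N_D$. Take holomorphic coordinates $(x,w)$ on $\Xb$ with $D=\{w=0\}$. By Taylor's theorem, $(x,\log w)$ differ from the corresponding coordinates on $N_D$ by $O(|w|)$, with all derivatives in the \emph{cylindrical metric} $|dx|^2+|dw/w|^2$. The same then holds for the two complex structures and for the two versions of $t$. We use the version on $N_D$, extended so that $t\geq2$ on $X$.

On $N_D$ write $\xi=-w\partial_w=\partial_t-\frac i2\partial_\theta$ and $\partial t=\frac12dt+i\eta$. Then $\partial_\theta$ generates the circle action, $\eta(\partial_\theta)=1$ and $d\eta=\omega_D$. The level sets $Y_t$ of $t$ carry the measure $d\nu=\eta\wedge\omega_D^{n-1}$, of mass $(2\pi)^n\sd$. With $z'=dz/dt=1/(nt^m)$ we have
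\begin{equation}\label{model}
\omega\equiv z\omega_D+z'dt\wedge\eta,\qquad\omega^n\equiv dt\wedge d\nu,\qquad
\frac gz\equiv g_D+\frac1{nt}\Big(\frac12dt^2+2\eta^2\Big).
\end{equation}
For a function $u$ of $z$, the model Laplacian is $z'u_{zz}$. In particular
\[
\Delta z\equiv0,\qquad\Delta\log t\equiv-\frac1{tz}.
\]
Integrating the closed negligible form $\omega-d(z\eta)$ from infinity, we can write $\omega=\omega_0+d\lambda$, where $\lambda\equiv z\eta$ and $\omega_0$ has compact support. This $\omega_0$ represents $[\omega_0]$.

For a small ball $U\subset D$, we call the universal cover of $p^{-1}(U)\cap\{|t-T|<\sqrt T\}$, with the K\"ahler form $\omega/T^{1/n}$, a \emph{local cover} at level $T$. By \eqref{model} local covers have uniformly bounded geometry. A ball of fixed radius in one of them covers each point of $X$ at most $C\sqrt T$ times.

Fix a nonincreasing cut-off function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(z/R)$.

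\begin{lemma}\label{flux}
Let $u,f\in L^1_{loc}(X)$ satisfy $\Delta u=f$, and suppose the negative part of $f$ is integrable. If $u=o(z)$, then $\int_Xf=0$. If $\int_{X_{2R}\setminus X_R}|u-at|=o(R^{2n})$ for some $a>0$, then $\int_Xf=\infty$.
\end{lemma}

\begin{proof}
We have $\int\chi_Rf=\int u\Delta\chi_R$, and $\Delta\chi_R\,\omega^n=R^{-2}\chi''(z/R)\,dz\wedge d\nu$ up to a rapidly decaying error. In the first case the right side tends to zero. In the second it equals $a(2\pi)^n\sd R^{n-1}\big(\int\chi''(x)x^ndx+o(1)\big)$, and $\int\chi''x^n=n(n-1)\int\chi x^{n-2}>0$.
\end{proof}

\begin{lemma}\label{barrier}
There is $R_0$ with the following properties.
\begin{enumerate}
\item Suppose $\Delta u\geq-A/(tz)$ on $X_R$, where $A>0$ and $R>R_0$, and $u$ has zero Dirichlet or Neumann boundary values. Then $u\leq\sup_{X_{R_0}}|u|+2A\log t$.
\item If $f$ is smooth, $|f|\leq A/(tz)$ and $\int_Xf=0$, then $\Delta\phi=f$ has a solution $\phi=O(\log t)$.
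\end{enumerate}
\end{lemma}

\begin{proof}
For large $R_0$ the function $u-2A\log t$ is subharmonic outside $X_{R_0}$, so (1) follows from the maximum principle. For (2), fix a function $\zeta$ of integral one supported in $X_{R_0}$. Solve the Neumann problem $\Delta\phi_R=f-\zeta\int_{X_R}f$ on $X_R$, with $\phi_R$ vanishing at a fixed point. Put $l_R=\sup_{X_{R_0}}|\phi_R|$. If $l_R\to\infty$ along a sequence, then by (1) the functions $\phi_R/l_R$ subconverge to a harmonic function which has a zero and whose absolute value attains the maximum $1$. This is impossible. So $l_R$ is bounded and $\phi_R$ subconverges to a solution.
\end{proof}

\section{Filtered bundles}\label{s:filt}

\subsection{Bundles of type $\alpha$}

\begin{lemma}\label{type}
A bundle $W$ on $D$ has type $\alpha$ if and only if it has a sequence of metrics whose curvatures are bounded with all derivatives and satisfy $\Lambda_{\omega_D}\Theta\to(n-1)\alpha$ uniformly. In that case:
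\begin{enumerate}
\item if $L\to W$ is a nonzero map from a line bundle, then $\deg L\leq\alpha\sd$, and equality implies that the map vanishes nowhere;
\item a saturated subsheaf of slope $\alpha\sd$ is a subbundle, and both it and the quotient have type $\alpha$.
\end{enumerate}
In particular types add under tensor and exterior products.
\end{lemma}

\begin{proof}
If $W$ has type $\alpha$, take Hermitian-Einstein metrics on its stable factors and rescale them so that the extension terms tend to zero.

Conversely suppose such metrics exist. Give $L$ its Hermitian-Einstein metric, and normalize the section $\sigma$ of $W\otimes L^{-1}$ in $L^2$. The identity $\int|\nabla\sigma|^2=\int\langle\Lambda\Theta\,\sigma,\sigma\rangle$ gives $\deg L\leq\alpha\sd$. In the case of equality $\|\nabla\sigma\|_{L^2}\to0$, while $\sigma$ is bounded in $C^2$ by elliptic estimates. So $|\sigma|$ tends uniformly to a positive constant. This proves (1).

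The existence of such metrics passes to exterior powers. Applying (1) to $\det S\to\Lambda^kW$ for subsheaves $S$ of rank $k$, we see that $W$ is semistable and that saturated subsheaves of the same slope are subbundles. Thus every Jordan-H\"older filtration consists of subbundles. Hence $W$ has type $\alpha$, and (2) follows.
\end{proof}

\subsection{Morphisms and degrees}

\begin{lemma}\label{morph}
Let $H,H'$ be adapted to $\cE,\cE'$. A holomorphic map $f:\Eb|_X\to\Eb{}'|_X$ extends to a morphism if and only if $|f|\leq e^{o(z)}$. If $H$ and $H'$ are HYM, this holds if and only if $f$ is parallel.
\end{lemma}

\begin{proof}
In adapted frames the bound says
\[
|f_{kj}|^2\leq e^{(\alpha_j-\alpha_k')t+(c_j-c_k')z+o(z)}.
\]
Since $|\alpha_j-\alpha_k'|<1$, this means that $f_{kj}$ extends holomorphically, and vanishes on $D$ when $(\alpha_k',c_k')>(\alpha_j,c_j)$. For HYM metrics,
\[
\Delta\log(1+|f|^2)\geq|\nabla f|^2(1+|f|^2)^{-2},
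\]
so the bound implies $\nabla f=0$ by Lemma \ref{flux}. A parallel map has constant norm.
\end{proof}

\begin{lemma}\label{degree}
Let $\cE$ be good and let $H$ be adapted, with $\Lambda F_H\in L^1$. Let $\Sb\subset\Eb$ be saturated, with orthogonal projection $\pi$. Then $\deg_1\Sb\leq0$, with equality if and only if $\pp\pi\in L^2$. In the case of equality,
\begin{equation}\label{CW}
\int_X\big(\tr(\pi\Lambda\Theta_H)-|\pp\pi|^2\big)=2\pi n\deg_2\Sb .
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be the rank of $\Sb$, $L=\det\Sb$, and $a=c_1(L)\cdot D^{n-1}/\sd$. Give $L|_X$ the metric $\bar h\,e^{at+c(\Sb)z}$, where $\bar h$ is smooth on $\Xb$ and Hermitian-Einstein on $D$. Then $\Lambda\Theta_L\equiv0$. Using $\omega=\omega_0+d\lambda$ and Stokes' theorem,
\begin{align*}
\int_X\Lambda\Theta_L&=2\pi n\,c_1(L)\cdot[\omega_0]^{n-1}+n\lim_{t\to\infty}\int_{Y_t}\Theta_L\wedge z^{n-1}\eta\wedge\omega_D^{n-2}\\
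&=2\pi n\,c_1(L)\cdot[\omega_0]^{n-1}-(2\pi)^n\sd\,c(\Sb)=2\pi n\deg_2\Sb .
\end{align*}
Let $\sigma:L\to\Lambda^k\Eb$ be the natural map and $u=\log|\sigma|^2$. Since $\sigma$ vanishes in codimension at least two,
\begin{equation}\label{CW2}
\Delta u=|\pp\pi|^2-\tr(\pi\Lambda\Theta_H)+\Lambda\Theta_L
\end{equation}
holds on $X$ as an identity of distributions and of $L^1_{loc}$ functions.

Let $\sigma_I$ be the coefficients of $\sigma$ in an adapted frame. Let $k_{\alpha,c}$ be the multiplicity of $(\alpha,c)$ among the weights of $\Sb$, and call $I$ leading if it has the same multiplicities. Near a general point of $D$ we have $u=(\alpha(\Sb)-a)t+o(z)$. This bounds from below the order of each $\sigma_I$ along $D$, so the upper bound for $u$ holds near every point of $D$. Thus
\begin{equation}\label{leading}
\log\sum_{I\text{ leading}}|\sigma_I|^2-o(z)\leq u-(\alpha(\Sb)-a)t\leq o(z).
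\end{equation}
On $D$ the leading coefficients define a nonzero map $L|_D\to\bigotimes\Lambda^{k_{\alpha,c}}V_{\alpha,c}$, whose target has type $\alpha(\Sb)$. By Lemma \ref{type}, $a\leq\alpha(\Sb)$, that is, $\deg_1\Sb\leq0$.

If equality holds, this map has no zeros, so $u=o(z)$. Then Lemma \ref{flux} and \eqref{CW2} give $\pp\pi\in L^2$ and \eqref{CW}. Suppose the inequality is strict. The logarithm in \eqref{leading} is plurisubharmonic and not identically $-\infty$ on $D$. By the submean value inequality in $w$, its $L^1$ norm on $X_{2R}\setminus X_R$ is $O(R^n)$. The second case of Lemma \ref{flux} now gives $\pp\pi\notin L^2$.
\end{proof}

\section{Holonomy at infinity and decay of the curvature}\label{s:hol}

Let $(E,H)$ be an instanton with Chern connection $A$. Let $\Gamma$ be the unitary automorphism of $E$ on the end given by holonomy around the circle orbits.

\begin{proposition}\label{hol}
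The conjugacy class of $\Gamma$ converges uniformly as $t\to\infty$. Its limiting eigenvalues are $e^{-2\pi i\alpha_j}$ with $\alpha_j\in[0,1)\cap\mathbb Q$. If $n=2$, then $\int_{t>T}|F|^2=O(T^{-1})$ and $|F|=O(z^{-3/2})$.
\end{proposition}

\begin{proof}
\textit{Step 1. The energy of the slices.} If $n=2$, the metric $tg/z$ has bounded geometry and the energy is conformally invariant. By $\varepsilon$-regularity $F$ is bounded in this metric, with all derivatives. If $n\geq3$, $F$ is bounded with all derivatives on local covers. In both cases $A$ solves the HYM equation of the model up to a negligible error.

Let $\Theta_D$ be the horizontal part of $\Theta$, and put
\[
K=\Lambda_{\omega_D}\Theta_D,\qquad Q=\Theta(\partial_t,\partial_\theta).
\]
Let $b$ be the horizontal part of $\iota_{\partial_\theta}\Theta$, measured with $g_D$. By \eqref{model} the equation gives
\begin{equation}\label{KQ}
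K\equiv-ntQ .
\end{equation}
Since $\Theta$ has type $(1,1)$, it follows that
\begin{equation}\label{FF}
\tr(F\wedge F)\wedge\omega_D^{n-2}\equiv\frac2{n-1}\Big(\frac{|K|^2}{nt}+\frac{|b|^2}2\Big)dt\wedge d\nu .
\end{equation}
Put
\[
I(t)=\int_{Y_t}\Big(\frac{|K|^2}{nt}+\frac{|b|^2}2\Big)d\nu,\qquad J(t)=\int_t^\infty I .
\]
Then $J$ is finite. For $n=2$ this is the hypothesis. For $n\geq3$, the left side of \eqref{FF} is the differential of $\tr(F\wedge F)\wedge\eta\wedge\omega_D^{n-3}$. The integral of this form over $Y_t$ is bounded, because $\Theta_D$ is. So we can choose $t_k\in[2^k,2^{k+1}]$ such that
\begin{equation}\label{goodslice}
\int_{Y_{t_k}}(|K|^2+|b|^2)\,d\nu\to0 .
\end{equation}

\textit{Step 2. The holonomy varies slowly.} We have $\nabla_\theta\Gamma=0$, and
\begin{equation}\label{dGamma}
|\nabla_t\Gamma|\leq\int_{\rm orbit}|Q|,\qquad|\nabla_D\Gamma|\leq C\int_{\rm orbit}|b| .
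\end{equation}
Let $f=\tr\Gamma^l$ for some $l$. This is a function on $[t_0,\infty)\times D$. By \eqref{KQ} and \eqref{dGamma},
\begin{equation}\label{Dir}
\int_T^\infty\!\!\int_D\big(t|\partial_tf|^2+|\nabla_Df|^2\big)dt\to0\qquad(T\to\infty).
\end{equation}
By the Cauchy-Schwarz inequality, the oscillation on $[T,4T]$ of the mean of $f$ over $D$ tends to zero.

The oscillation of $f$ on $\{T\}\times D$ also tends to zero. For $n\geq3$ this follows from $|b|=O(t^{-1/2})$. For $n=2$ consider $[T,T+\sqrt T]\times D$ with the metric $dt^2+Tg_D$. In this metric $f$ is uniformly Lipschitz by Step 1, and its Dirichlet energy tends to zero by \eqref{Dir}. These spaces are three-dimensional and are all rescalings of one space. The scale invariant Sobolev inequality shows that $f$ minus its mean tends to zero in $L^6$, and hence uniformly by the Lipschitz bound.

So the oscillation of the conjugacy class of $\Gamma$ on $\{T\leq t\leq4T\}$ tends to zero.

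\textit{Step 3. Quantization.} Take a limit of the conjugacy classes along a subsequence of the $t_k$, with an eigenvalue $e^{-2\pi i\alpha}$ of multiplicity $l$. On $Y_{t_k}$ let $\pi$ be the spectral projection of $\Gamma$ for the nearby eigenvalues. The determinant of its image has a connection with curvature
\[
\Theta'=\tr(\pi\Theta)+O(|\nabla\pi|^2)
\]
and with holonomy $e^{-2\pi i\phi}$ around the orbits, where $\phi\to l\alpha$ uniformly. Subtracting $i\phi\eta$ makes this holonomy trivial. The new connection is therefore the pull-back of a connection on a line bundle $L\to D$, plus a form which vanishes on $\partial_\theta$. That form contributes nothing to the following integral, by Stokes' theorem:
\[
\int_{Y_{t_k}}\Theta'\wedge\eta\wedge\omega_D^{n-2}+\int_{Y_{t_k}}\phi\,d\nu=(2\pi)^n\deg L .
\]
The first term tends to zero by \eqref{goodslice} and \eqref{dGamma}. Hence $l\alpha\sd\in\mathbb Z$. So only finitely many classes can be limits along the $t_k$, and Step 2 shows that the class converges.

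\textit{Step 4. Decay when $n=2$.} For large $t$ define a smooth hermitian endomorphism $\varphi\to0$ as follows: on an eigenspace where $\Gamma=e^{-2\pi i\lambda}$, with $\lambda$ close to $\alpha_j$, put $\varphi=\lambda-\alpha_j$. Then $\nabla_\theta\varphi=0$. The holonomy of $A'=A-i\varphi\eta$ around the orbits has a fixed finite order $N$. So $A'$-parallel transport along the orbits is a unitary action of $\mathbb R/2\pi N\mathbb Z$.

Let $\bar A$ be the average of $A'$ under this action, and $a=A'-\bar A$. Then $a(\partial_\theta)=0$ and $\iota_{\partial_\theta}F_{\bar A}=0$. In particular $\tr F_{\bar A}\wedge F_{\bar A}=0$. The form $a$ has mean zero, and its Lie derivative along the action is
\[
\iota_{\partial_\theta}F_{A'}=\iota_{\partial_\theta}F_A+i\,d_A\varphi .
\]
By \eqref{dGamma}, the restrictions of both $\iota_{\partial_\theta}F_{A'}$ and $a$ to $Y_t$ have $L^2$ norm at most $C\|b\|_{L^2(Y_t)}$.

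Apply the formula
\begin{equation}\label{transg}
\tr F_1^2-\tr F_0^2=d\tr\big(\beta\wedge(F_0+F_1)-\tfrac13\beta^3\big),\qquad\beta=A_1-A_0,
\end{equation}
to the pairs $(\bar A,A')$ and $(A',A)$. We get $\tr F_A^2=d\Omega$. On $Y_t$ the first pair contributes only $-\eta\wedge\tr(a\wedge\iota_{\partial_\theta}F_{A'})$ to $\Omega$. The second contributes $\tr\big(i\varphi\eta\wedge(2F_A-i\varphi\omega_D)\big)$. Therefore
\[
\int_{Y_t}\Omega=\int_{Y_t}\big(2\tr(\varphi K)+|\varphi|^2\big)d\nu+O\big(\|b\|^2_{L^2(Y_t)}\big).
\]
This tends to zero along $t_k$. By \eqref{FF} and $-2\tr(\varphi K)-|\varphi|^2\leq|K|^2$,
\[
2J(t)\equiv-\int_{Y_t}\Omega\leq\int_{Y_t}(|K|^2+C|b|^2)\,d\nu\leq2(t+C)I(t).
\]
Since $J'=-I$, the derivative of $(t+C)J$ is bounded above by a negligible function. Hence $J=O(1/t)$. A ball of fixed radius in a local cover at level $T$ now has energy $O(\sqrt T/T)$. By $\varepsilon$-regularity $|F|_{g/z}=O(t^{-1/4})$, which is the stated bound.
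\end{proof}

From now on, in every dimension, $F$ is bounded with all derivatives on local covers.

\section{Extension across the divisor}\label{s:ext}

\subsection{A lemma on holomorphic frames}
Let $U\subset\mathbb C^{n-1}$ be a ball and $\tau=-\log|w|^2$. Let $a=\diag(a_1,\dots,a_r)$ be real, with $|a_j-a_l|<1$. Consider a hermitian holomorphic bundle $(E,H)$ on $U\times\{\tau_0<\tau<\infty\}$. An \emph{$\varepsilon$-frame at level $k$} is a holomorphic frame $f^k$ on $U\times\{|\tau-k|<3\}$ in which
\[
(1-\varepsilon)e^{a(\tau-k)}\leq H\leq(1+\varepsilon)e^{a(\tau-k)} .
\]
The next lemma is a version of the Lyapunov-Perron method \cite{Co} with holomorphic parameters.

\begin{lemma}\label{perron}
For every sufficiently small $\gamma>0$ there is $\varepsilon=\varepsilon(a,\gamma)>0$ with the following property. If $\varepsilon$-frames exist at all integer levels $k\geq k_0$, then there is a holomorphic frame $s$ on $\frac12U\times\{\tau\geq k_0\}$ such that $|s_j-f_j^{k_0}|\leq\gamma$ on $\{\tau=k_0\}$, and in which
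\[
C^{-1}e^{(a-\gamma)\tau}\leq H\leq Ce^{(a+\gamma)\tau}.
\]
\end{lemma}

\begin{proof}
Rescale $w$ so that $k_0=0$. A holomorphic isometry of the flat metric $G=e^{a\tau}$ is parallel. Since $|a_j-a_l|<1$, it is a constant unitary matrix commuting with $a$. By Montel's theorem, after multiplying $f^1,f^2,\dots$ successively by such matrices, the frames $f^ke^{ak/2}$ and $f^{k+1}e^{a(k+1)/2}$ differ on $\frac12U\times\{k-1\leq\tau\leq k+2\}$ by a matrix within $\varepsilon'$ of the identity. Here we use the operator norm of $G$, and $\varepsilon'\to0$ as $\varepsilon\to0$.

Interpolate between these frames on $k\leq\tau\leq k+1$ by cut-off functions of $\tau$. We get a smooth frame $f$, equal to $f^0$ for $\tau\leq0$, in which $H$ is close to $G$. It satisfies
\[
\pp f=f\beta\,\frac{d\bar w}{\bar w},
\]
where $\beta$ is holomorphic in $x$, supported in $\{\tau\geq0\}$, and $|\beta|_G\leq C\varepsilon'$.

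Fix $j$. On the full cylinder $\mathbb C^*$ consider the Hilbert space with norm squared $\int|u|_G^2e^{-(a_j+\gamma)\tau}d\tau\,d\theta$. As $a_j+\gamma\notin a_l+\mathbb Z$ for all $l$, the Fourier transform shows that $\bar w\partial_{\bar w}$ has an inverse $\mathcal G$ on this space, of norm at most $C/\gamma$. Let $\mathbf e_j$ be the $j$th basis vector, and put
\[
u_j=-(1+\mathcal G\beta)^{-1}\mathcal G\beta\,\mathbf e_j,\qquad s_j=f\,(\mathbf e_j+u_j).
\]
For small $\varepsilon$ the Neumann series converges, $u_j$ is holomorphic in $x$, and $\|u_j\|\leq C_\gamma\varepsilon'$. So $s_j$ is holomorphic. The mean value inequality in the frames $f^k$ gives $|s_j|^2\leq Ce^{(a_j+\gamma)\tau}$, and $|s_j-f_j^0|\leq C_\gamma\varepsilon'$ on $\{\tau=0\}$.

The same construction on $E^*$ gives sections $\phi_l$ with $|\phi_l|^2\leq Ce^{(-a_l+\gamma)\tau}$, close to the dual of $f^0$ on $\{\tau=0\}$. The functions $M_{lj}=\phi_l(s_j)$ satisfy $|M_{lj}|^2\leq Ce^{(a_j-a_l+2\gamma)\tau}$. They therefore extend across $w=0$, and vanish there if $a_j<a_l$. By the maximum principle $M$ is close to the identity on $\{\tau\geq0\}$. Hence $s$ is a frame. The matrix $M^{-1}$ is block triangular on $w=0$ in the same way as $M$. So the dual frame $\sum_l(M^{-1})_{jl}\phi_l$ satisfies the same bounds as the $\phi_j$. This gives the lower bound for $H$.
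\end{proof}

\subsection{The holonomy filtration}

\begin{proposition}\label{primary}
An instanton extends to a holomorphic bundle $\Eb$ on $\Xb$, with a filtration of $\Eb|_D$ by holomorphic subbundles with weights $\alpha_j$, such that in frames compatible with this filtration
\begin{equation}\label{first}
\diag(e^{\alpha_jt-o(t)})\leq H\leq\diag(e^{\alpha_jt+o(t)}).
\end{equation}
\end{proposition}

\begin{proof}
Use coordinates $(x,w)$ on $\Xb$ centered at a point of $D$. In the cylindrical metric $F$ is bounded with all derivatives, and its contractions with $w\partial_w$ and $\bar w\partial_{\bar w}$ are $O(t^{-1/2})$. Restrict to $\{|x|<2\delta,\ |\tau-k|<4\}$, rescale $x$ by $\delta$ and translate $\tau$ by $k$. As $\delta\to0$ and $k\to\infty$ the curvature tends to zero. By Proposition \ref{hol}, the connection converges smoothly modulo gauge to the flat connection of the metric $\diag(e^{\alpha_j\tau})$. The domain is Stein, so H\"ormander's estimate perturbs the standard frame of the limit to a holomorphic frame of $E$. Thus for every $\varepsilon$ there are $\varepsilon$-frames at all large levels over some ball $U$.

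Apply Lemma \ref{perron}. The matrix relating two of the resulting frames has entries whose squared moduli are $O(e^{(\alpha_j-\alpha_l+2\gamma)t})$. So it extends across $D$ and is block triangular there, and the same is true of its inverse. These frames define $\Eb$ and the filtration. Since $\gamma$ is arbitrary and $D$ is compact, \eqref{first} follows.
\end{proof}

\subsection{Reduction to a path of metrics on $D$}
Let $V=\bigoplus V_\alpha$ be the associated graded bundle on $D$. We also write $\alpha$ for the endomorphism of $V$ which is multiplication by $\alpha$ on $V_\alpha$. Near $D$ choose a smooth isomorphism $\Eb\cong p^*V$ which restricts on $D$ to a splitting of the filtration.

A frame $s$ as in \eqref{first} induces a holomorphic frame $v$ of $p^*V$. The matrix expressing $s$ in terms of $v$ differs from the identity by $O(|w|)$, except in entries which lower the weight. After conjugation by $e^{\alpha t/2}$ it is therefore $1+O(e^{-\delta t})$, with all derivatives, for some $\delta>0$. By \eqref{first} and Cauchy estimates in the $\varepsilon$-frames, the matrix of $H$ in the frame $se^{-\alpha t/2}$, its inverse and all its derivatives are bounded by $e^{o(t)}$. It follows that $s$ and $v$ differ by a relative error $O(e^{-\delta t/2})$ in the metric $H$, and that $A$ differs negligibly from the Chern connection of $(p^*V,H)$ on the model. In the rest of this section we use the latter connection.

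Define an endomorphism $\Phi$ of $p^*V$ by $\nabla_\xi v=(\alpha+\Phi)v$ for sections $v$ pulled back from $D$. Since $\nabla_{\bar\xi}v=0$, we have
\begin{equation}\label{Phidef}
\nabla_tv=\tfrac12(\alpha+\Phi)v,\qquad\nabla_\theta v=i(\alpha+\Phi)v,\qquad\pp\Phi=-\iota_\xi F .
\end{equation}

\begin{lemma}\label{Phi}
$|\Phi|_H\to0$ uniformly as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix a point of $D$ and a nonzero $v\in V_\alpha$ there, viewed as a holomorphic section over the fibre of $p$. Let $B=-i\nabla_\theta$, acting on $L^2$ sections over the orbit at level $t$. It is self-adjoint, and by Proposition \ref{hol} its spectrum is within $o(1)$ of $\{\alpha_j\}+\mathbb Z$. We have $\nabla_tv=\frac12Bv$ and $[\nabla_t,B]=-Q=O(1/t)$. Hence
\[
\mathcal N=\frac d{dt}\log\|v\|^2=\frac{\langle Bv,v\rangle}{\|v\|^2}
\quad\text{satisfies}\quad
\mathcal N'=\frac{\|(B-\mathcal N)v\|^2}{\|v\|^2}+O(1/t).
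\]
For small $\gamma>0$ there is thus $t_\gamma$, independent of $v$, such that $\mathcal N'>0$ whenever $t\geq t_\gamma$ and $\mathcal N=\alpha\pm\gamma$.

By \eqref{first}, $\log\|v\|^2=\alpha t+o(t)$. So $\mathcal N\leq\alpha+\gamma$ for all $t\geq t_\gamma$. Also $\mathcal N>\alpha-\gamma$ at some $t\geq t_\gamma$, and then at all later times. This condition is open in $v$, and the sphere bundle of $V_\alpha$ is compact. Hence $\mathcal N\to\alpha$ uniformly in $v$.

Integrating the equation for $\mathcal N'$ over $[T-1,T+1]$ shows that $(B-\alpha)v$ is $o(\|v\|)$ in $L^2$ on this cylinder. Since $v$ is holomorphic, elliptic estimates and interpolation give the same bound pointwise at level $T$. So $|v|$ is almost constant on the orbit, and $|\Phi v|=o(|v|)$ uniformly for $v\in V_\alpha$. In particular $\Gamma v=e^{-2\pi i\alpha}v+o(|v|)$. As $\Gamma$ is unitary, the different $V_\alpha$ are asymptotically orthogonal. The lemma follows.
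\end{proof}

\begin{lemma}\label{average}
There are metrics $h_t$ on each $V_\alpha$ such that $H^{-1}\bigoplus_\alpha e^{\alpha t}h_t\equiv\mathrm{id}$.
\end{lemma}

\begin{proof}
By Lemma \ref{Phi} and the last equation in \eqref{Phidef}, $\Phi$ is bounded with all derivatives on local covers. Let $\psi_\theta$ act on $p^*V$ by rotation through $\theta$, followed by $e^{-i\alpha\theta}$. This action is holomorphic and has a finite period $2\pi N$. By \eqref{Phidef}, an orbit $\tilde v(\theta)=\psi_\theta v$ satisfies $\nabla_\theta\tilde v=i\Phi\tilde v$. So the Lie derivative of $H$ along the action is $H\Psi$, where $\Psi=i(\Phi-\Phi^*)$.

Along one circle take a frame $\tilde v_j$ of such orbits, orthonormal at one point. The functions $\langle\Psi\tilde v_j,\tilde v_l\rangle$ are derivatives of periodic functions and so have mean zero. As $\Phi$ is small, this gives $\sup|\Psi|\leq C\sup|\nabla_\theta\Psi|$ on the circle. By interpolation along the circle,
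\[
\sup|\Psi|\leq C_k\sup|\nabla_\theta^k\Psi|\leq C_k't^{-k/2}\qquad\text{for every }k.
\]
The last inequality holds because $\sqrt t\,\partial_\theta$ is bounded with all derivatives on local covers. Interpolating again, $\Psi$ is negligible. Hence $H$ differs negligibly from its average under $\psi_\theta$. The average is invariant under $\psi_{2\pi}=e^{-2\pi i\alpha}$, so it is block diagonal, and each block is rotation invariant.
\end{proof}

\subsection{The mass filtration}
Fix $\alpha$ and consider the metrics $h=h_t$ on $V_\alpha$. A dot denotes $\partial_t$. Redefine $\Phi=h^{-1}\dot h$, which changes it negligibly, and put
\[
P=h^{-1}\partial_zh=nt^m\Phi .
\]
For the metric $e^{\alpha t}h_t$ we have $\Theta_D=\Theta_h-(\alpha+\Phi)\omega_D$ and $Q=-\dot\Phi$. So \eqref{KQ} becomes
\begin{equation}\label{red}
z\dot P\equiv\Lambda_{\omega_D}\Theta_h-(n-1)\alpha .
\end{equation}
Give $D\times[t_0,\infty)$ the metric $g_D+d\rho^2$, where $\rho=\sqrt t$. On $V_\alpha$ over this space use the unitary connection $\nabla$ which is the Chern connection of $h_t$ along $D$, and has $\nabla_t=\partial_t+\frac12\Phi$. Its curvature is $\Theta|_{\ker\eta}+(\alpha+\Phi)\omega_D$, which is bounded with all derivatives.

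Differentiating \eqref{red} in $t$ gives $nt\ddot P+\dot P\equiv\Lambda_{\omega_D}i\pp\partial_hP$. Now
\[
\Lambda_{\omega_D}i\pp\partial_hP=\tfrac12\nabla_D^*\nabla_DP+\tfrac12[\Lambda_{\omega_D}\Theta_h,P],\qquad
nt\nabla_t^2P=nt\ddot P+\tfrac12[P,z\dot P].
\]
The commutators cancel by \eqref{red}, and we obtain the linear equation
\begin{equation}\label{linear}
\mathcal LP\equiv0,\qquad\mathcal L=nt\nabla_t^2+\nabla_t-\tfrac12\nabla_D^*\nabla_D .
\end{equation}

\begin{lemma}\label{P}
The eigenvalues of $P$ converge uniformly to constants $c_j$. Moreover, uniformly on $D$,
\[
|\nabla P|\to0,\qquad\int_z^{z+1}|\partial_zP|\,dz\to0,\qquad\Lambda_{\omega_D}\Theta_h\to(n-1)\alpha .
\]
\end{lemma}

\begin{proof}
On functions we have $\mathcal L(t^m)=0$ and $\mathcal L(t^{-1})=(2n-1)t^{-2}$. By \eqref{linear} and Kato's inequality, the function
\[
\sqrt{1+|P|^2}+t^{-1}-\varepsilon t^m
\]
is a strict subsolution for $t\geq t_1$, where $t_1$ is independent of $\varepsilon>0$. It tends to $-\infty$, because $P=o(t^m)$ by Lemma \ref{Phi}. The maximum principle shows that $P$ is bounded. Since $\mathcal L$ is uniformly elliptic for $g_D+d\rho^2$, all derivatives of $P$ are bounded.

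Put $q=nt|\nabla_tP|^2+\frac12|\nabla_DP|^2$, $f_l(t)=\int_D\tr P^l$ and $y=t^m$. For a function $f$ of $t$,
\[
\mathcal Lf\,dt=nm\,y\,f_{yy}\,dy .
\]
Since $\mathcal Lf_2\equiv2\int_Dq$, the bounded function $f_2$ is convex in $y$ up to a negligible term. A bounded convex function on a half-line satisfies $\int yf_{yy}\,dy<\infty$. Therefore
\begin{equation}\label{qint}
\int^\infty\!\!\int_Dq\,dt<\infty .
\end{equation}
For every $l$ we have $|\mathcal Lf_l|\leq C\int_Dq$ up to a negligible term. So $\int y|(f_l)_{yy}|\,dy<\infty$, and the bounded function $f_l$ converges.

Let $a_k$ be the $L^2$ norm of $\nabla P$ on $\{k-1\leq\rho\leq k+2\}$. By \eqref{qint}, $\sum ka_k^2<\infty$. By interpolation, $|\nabla P|\leq C_\varepsilon a_k^{1-\varepsilon}$ on $\{k\leq\rho\leq k+1\}$ for every $\varepsilon>0$. Hence $\nabla P\to0$, and $\tr P^l$ converges uniformly for every $l$.

A unit interval in $z$ has $\rho$-length at most $C\rho^{1-2/n}$. By H\"older's inequality,
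\[
\int_z^{z+1}|\partial_zP|\,dz\leq C_\varepsilon\,\rho^{(1-2/n)(1+\varepsilon)/2}\rho^{-(1-\varepsilon)/2},
\]
which tends to zero if $\varepsilon<1/(n-1)$. Finally $z\dot P=\frac12t^{1/n-1/2}\nabla_\rho P\to0$, so the last assertion follows from \eqref{red}.
\end{proof}

\begin{theorem}\label{algebraic}
Every instanton extends to a good filtered bundle to which its metric is adapted.
\end{theorem}

\begin{proof}
Fix $\alpha$, and choose $\lambda>0$ with $\lambda\sup|P|\leq\frac18$. Over a small ball $U\subset D$, pull $V_\alpha$ back to $U\times\{\tau_0<\tau<\infty\}$. Give it the auxiliary metric $\hat H$ which at $(x,w)$ is the value of $h$ at $x$ and $z=\lambda\tau$. Put $a=\diag(\lambda c_j)$.

Given $\varepsilon$, we claim that $\hat H$ has $\varepsilon$-frames at all large levels if $U$ is small. The curvature of $h$ and $\nabla P$ are bounded. So at $z=\lambda k$ there is a holomorphic frame of $V_\alpha|_U$ in which $h$ is close to the identity and $P$ is close to $\diag(c_j)$. By Lemma \ref{P} and $\partial_zh=hP$, the matrix $P$ stays close to $\diag(c_j)$ for $|\tau-k|<3$. Thus this frame, which is independent of $w$, is an $\varepsilon$-frame.

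Let $s$ be the frame given by Lemma \ref{perron}. In a fixed frame of $V_\alpha|_U$ we have $C^{-1}e^{-\tau/8}\leq\hat H\leq Ce^{\tau/8}$. So $s$ and its dual frame extend holomorphically across $w=0$. Put $v_j(x)=s_j(x,0)$. Since $|s_j-v_j|^2\leq Ce^{-7\tau/8}$, the holomorphic frame $v$ of $V_\alpha|_{\frac12U}$ satisfies the same estimate as $s$:
\[
C^{-1}\diag\big(e^{(c_j-\gamma/\lambda)z}\big)\leq h\leq C\diag\big(e^{(c_j+\gamma/\lambda)z}\big).
\]
As $\gamma$ is arbitrary, the spaces
\[
V_\alpha^{\leq c}=\{v:\limsup z^{-1}\log|v|_h^2\leq c\}
\]
form holomorphic subbundles, locally spanned by the $v_j$ with $c_j\leq c$. In frames compatible with them, $h$ lies between the matrices $\diag(e^{c_jz\pm o(z)})$. Use these subbundles to refine the filtration of Proposition \ref{primary}. By Lemma \ref{average} and the comparison of frames preceding \eqref{Phidef}, $H$ satisfies \eqref{adapted}.

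It remains to prove goodness. By Lemmas \ref{P} and \ref{type}, $V_\alpha$ has type $\alpha$. The vector $v_j$ is the mean of $s_j$ over the circle $\tau=k_0$, so it is within $\gamma$ of $f_j^{k_0}$. Take $\gamma$ small and cover $D$ by finitely many balls. We find that, at every large level $k_0$, the bundle $V_\alpha^{\leq c}$ is $h$-close to the spectral subbundle of $P$ for the eigenvalues near those $c_j$ with $c_j\leq c$. The two are therefore isomorphic as smooth bundles. If $\pi$ is the spectral projection, their determinant has a connection with curvature $\tr(\pi\Theta_h)+O(|\nabla\pi|^2)$. Letting $k_0\to\infty$ and using Lemma \ref{P}, we see that $V_\alpha^{\leq c}$ has slope $\alpha\sd$. By Lemma \ref{type}(2), each $V_{\alpha,c}$ has type $\alpha$.
\end{proof}

\section{Existence of instantons}\label{s:exist}

\subsection{The initial metric}
Let $\cE$ be good. Refine its filtration so that the successive quotients $W_1,W_2,\dots$ are stable bundles, with nondecreasing weights $(\alpha_j,c_j)$. Let $h_j$ be a Hermitian-Einstein metric on $W_j$. Near $D$ choose a smooth isomorphism $\Eb\cong\bigoplus p^*W_j$ which splits this flag on $D$. Let $H_0$ be a metric on $E=\Eb|_X$ which near infinity equals
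\[
H_0=\bigoplus_je^{\alpha_jt+c_jz}\,t^{4j}\,h_j .
\]
It is adapted.

Compare $\pp_{\Eb}$ with the direct sum operator. Entries which map $W_l$ to $W_j$ with $j<l$ have norm $O(t^{-2})$ with respect to $H_0$ and the cylindrical metric. The other entries have a factor $O(|w|)$ and are exponentially small. The same bounds hold for their derivatives. So the Chern connection of $H_0$ differs from the diagonal one by $O(t^{-2})$ in the cylindrical $C^1$ norm. The diagonal connection has curvature
\[
\Theta_{h_j}-\alpha_j\omega_D-i\partial\pp(c_jz+4j\log t).
\]
Writing $F_0$ for the curvature of $H_0$, we conclude that
\begin{equation}\label{H0}
|\Lambda F_0|\leq\frac C{tz},\qquad|F_0|\leq\frac Cz,\qquad|F_0(w\partial_w,\bar w\partial_{\bar w})|\leq Ct^{-3/2}.
\end{equation}
If $n=2$, then $\Theta_{h_j}=\alpha_j\omega_D$. So $|F_0|\leq Cz^{-2}$ and $F_0\in L^2$.

\begin{lemma}\label{subsheaf}
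Let $S\subset E$ be a saturated coherent subsheaf on $X$ whose $H_0$-orthogonal projection satisfies $\pp\pi\in L^2$. Then $S$ extends to a saturated subsheaf of $\Eb$.
\end{lemma}

\begin{proof}
We restrict to discs, as in \cite{Si,LN}. Use coordinates $(x,w)$ near a point of $D$. For almost every $x$, the sheaf $S$ is a subbundle along the punctured disc over $x$, and $\pp\pi$ restricted to this disc is square integrable. This follows from Fubini's theorem, since $|w\partial_w|_g$ is bounded and $\omega^n$ is comparable to the cylindrical volume form.

Let $\sigma$ be a holomorphic generator of $\det S\subset\Lambda^kE$ on such a disc. By the last bound in \eqref{H0}, for large $C$ the function $\log|\sigma|^2-C\sqrt\tau$ is subharmonic with finite Riesz mass. It is therefore the sum of a nonpositive Green potential, a multiple of $\tau$, and $\operatorname{Re}f$ for a holomorphic function $f$ on the punctured disc. Replacing $\sigma$ by $e^{-f/2}\sigma$ gives $\log|\sigma|^2\leq C\tau$. So the coefficients of $\sigma$ in a frame of $\Lambda^k\Eb$ are meromorphic at $w=0$.

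The ratios of the Pl\"ucker coordinates of $S$ are thus meromorphic functions on $\{w\neq0\}$ which extend meromorphically on almost every disc. By Levi's extension theorem \cite[Chapter 1]{Siu}, a function with this property is meromorphic across $\{w=0\}$. These ratios define the extension of $S$.
\end{proof}

\subsection{Solving the equation}
Let $H=H_0e^s$ and $H_\kappa=H_0e^{\kappa s}$ for $0\leq\kappa\leq1$. Denote the corresponding operators and curvatures by $\partial_\kappa$ and $\Theta_\kappa$. From $\frac d{d\kappa}\Theta_\kappa=i\pp\partial_\kappa s$ we get
\begin{equation}\label{var}
\frac d{d\kappa}\tr(s\Theta_\kappa)=-\frac i2\partial\pp|s|^2+i\tr(\partial_\kappa s\wedge\pp s).
\end{equation}
Put $\mathcal D(s)=\int_0^1|\pp s|^2_{H_\kappa}d\kappa$. In an eigenbasis of $s$, the component of $\pp s$ from the eigenvalue $\lambda$ to the eigenvalue $\lambda'$ enters $\mathcal D$ with the weight
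\[
\vartheta(\lambda,\lambda')=\frac{e^{\lambda'-\lambda}-1}{\lambda'-\lambda}.
\]
In particular $\mathcal D\geq|\pp|s||^2$ and $\mathcal D\geq c|\pp s|^2/(1+|s|)$. If $H$ is HYM, then \eqref{var} gives
\begin{equation}\label{bochner}
\tfrac12\Delta|s|^2=\mathcal D(s)+\tr(s\Lambda\Theta_0),\qquad\Delta|s|\geq-|\Lambda\Theta_0| .
\end{equation}
These formulas hold for any reference metric in place of $H_0$.

\begin{proposition}\label{solve}
If $\cE$ is stable, there is an HYM metric $H=H_0e^s$ with $|s|=O(\log t)$.
\end{proposition}

\begin{proof}
By Lemma \ref{degree}, $\int_X\tr\Lambda\Theta_0=0$. By Lemma \ref{barrier}(2) there is $\phi=O(\log t)$ such that $H_1=H_0e^\phi$ has $\Lambda\Theta_{H_1}$ equal to the trace-free part of $\Lambda\Theta_0$. Donaldson's theorem \cite{D92} gives an HYM metric $H_1e^{s_R}$ on $X_R$ with $s_R=0$ on the boundary. The function $\tr s_R$ is harmonic, so it vanishes. Put $l_R=\sup_{X_{R_0}}|s_R|$. By \eqref{bochner}, \eqref{H0} and Lemma \ref{barrier}(1),
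\begin{equation}\label{logbound}
|s_R|\leq l_R+C\log t .
\end{equation}
If $l_R$ is bounded along a sequence $R\to\infty$, the interior estimates of \cite{BS} give a smooth limit, and we are done.

Suppose instead that $l_R\to\infty$, and put $u_R=s_R/l_R$. Integrating \eqref{bochner} over $X_R$ gives
\[
\int_{X_R}\tr(u_R\Lambda\Theta_{H_1})+\int_{X_R}\big\langle l_R\vartheta(l_Ru_R)\pp u_R,\pp u_R\big\rangle=0 .
\]
The first integrand is dominated by $C\log t/(tz)$, which is integrable. As $l\to\infty$, the function $l\vartheta(l\lambda,l\lambda')$ increases to $(\lambda-\lambda')^{-1}$ if $\lambda>\lambda'$, and to $\infty$ otherwise. So $u_R$ subconverges weakly in $W^{1,2}_{loc}$ to a trace-free limit $u$. By \eqref{logbound}, $|u|\leq1$. By \eqref{bochner} and the mean value inequality,
\[
1\leq C\|u_R\|_{L^1(X_{R_0+1})}+C/l_R,
\]
so $u\neq0$. Dominated convergence and lower semicontinuity give
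\[
\int_X\tr(u\Lambda\Theta_{H_1})+\int_X\langle\Xi(u)\pp u,\pp u\rangle\leq0
\]
for every smooth positive function $\Xi$ with $\Xi(\lambda,\lambda')<(\lambda-\lambda')^{-1}$ for $\lambda>\lambda'$.

We now apply Simpson's argument \cite[Lemmas 5.5--5.7]{Si}; see \cite{Mo20} and \cite[Section 5]{Z} for infinite volume. It uses only this inequality, the boundedness of $u$ and the integrability of $\Lambda\Theta_{H_1}$. It shows that the eigenvalues of $u$ are constant, and that some spectral projection $\pi\neq0,\mathrm{id}$ of $u$ is weakly holomorphic and satisfies
\[
\pp\pi\in L^2,\qquad\int_X\big(\tr(\pi\Lambda\Theta_{H_1})-|\pp\pi|^2\big)\geq0 .
\]
By \cite{UY}, $\pi$ is the projection onto a saturated coherent subsheaf of $E$. Since $H_1$ is conformal to $H_0$, Lemma \ref{subsheaf} extends it to $\Sb\subset\Eb$. Lemma \ref{degree}, applied to $H_1$, gives $\deg_1\Sb=0$ and $\deg_2\Sb\geq0$. This contradicts stability.
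\end{proof}

\subsection{The curvature of the solution}

\begin{proposition}\label{curv}
The metric of Proposition \ref{solve} is an instanton. If $n=2$, it satisfies \eqref{energy}.
\end{proposition}

\begin{proof}
Since $|s|^2=o(z)$ and $|s||\Lambda F_0|\in L^1$, Lemma \ref{flux} and \eqref{bochner} give $\mathcal D\in L^1$. Following \cite[Section 3]{Si}, we compare Chern-Weil forms. By \eqref{var},
\[
\tr F_H^2-\tr F_0^2=2i\partial\pp\big(\tr(s\Theta_0)+\mathcal R\big),\qquad
\mathcal R=\int_0^1(1-\kappa)\,i\tr(\partial_\kappa s\wedge\pp s)\,d\kappa .
\]
Here $\mathcal R\geq0$ and $\Lambda\mathcal R\leq\mathcal D$. So for every compactly supported function $\zeta$,
\begin{equation}\label{BC}
\Big|\int\zeta\,(\tr F_H^2-\tr F_0^2)\wedge\omega^{n-2}\Big|\leq C\int\big(|\partial\pp\zeta|\,\mathcal D+|\nabla\zeta||\pp s||F_0|\big).
\end{equation}
Recall that $|\pp s|^2\leq C\mathcal D\log t$. Recall also that $\tr F_H^2\wedge\omega^{n-2}$ is a positive constant times $|F_H|^2\omega^n$, since $H$ is HYM.

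\textit{Case 1. $n=2$.} Take $\zeta=\chi_R$. Then $|\nabla\zeta|\leq CR^{-3/2}$ and $|\partial\pp\zeta|\leq CR^{-3}$, so the right side of \eqref{BC} tends to zero. Hence $F_H\in L^2$ and $\int\tr F_H^2=\int\tr F_0^2$.

To evaluate this, take a smooth connection on $\Eb$ which near $D$ is the sum of the pull-backs of the Chern connections of the $h_j$. Its Chern-Weil integral is $8\pi^2(c_2-\frac12c_1^2)$. On $Y_t$, the diagonal connection above differs from it by $i(\alpha_j+o(1))\eta$ on $W_j$. The further difference from the connection of $H_0$ is $O(t^{-2})$. By \eqref{transg} the boundary term tends to
\[
\sum_j\operatorname{rank}(W_j)\,(2\alpha_j^2-\alpha_j^2)\,(2\pi)^2\sd .
\]
This proves \eqref{energy}.

\textit{Case 2. $n\geq3$.} Apply \eqref{BC} on a local cover at level $T$, with its rescaled metric. Rescaling multiplies $\mathcal D\,\omega^n$ by $T^{1/n-1}$, and the covering multiplicity is $O(\sqrt T)$. So on a ball of fixed radius the integral of $\mathcal D$ is $O(T^{1/n-1/2})$. The integral of $|\pp s|^2$ is $O(T^{1/n-1/2}\log T)$. Both tend to zero, and $F_0$ is bounded. Let $\zeta$ be a cut-off function at a fixed small scale $r$. Then for all large $T$,
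\[
r^{4-2n}\int_{B_r}|F_H|^2\leq Cr^4+o(1),
\]
with $C$ independent of $r$. For small $r$, $\varepsilon$-regularity bounds $F_H$ on the local covers. That is, $|F_H|=O(z^{-1})$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{algebraic} gives a good filtered extension of any instanton. Lemma \ref{morph}, applied to the identity, shows that it is unique. The same lemma proves (3).

Suppose the instanton is irreducible. Lemma \ref{degree} gives $\deg_2\Eb=0$, and $\deg_1\Sb\leq0$ for every saturated $\Sb$. If $\deg_1\Sb=0$, then
\[
2\pi n\deg_2\Sb=-\int_X|\pp\pi|^2 .
\]
This is negative when $0\neq\Sb\neq\Eb$, since otherwise $\pi$ would be parallel. So $\cE$ is stable. A general instanton is an orthogonal sum of irreducible ones, so its filtered bundle is polystable. It is not stable if there is more than one summand. This proves (1).

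Part (2) follows from Propositions \ref{solve} and \ref{curv}, applied to each stable summand. Finally, an isomorphism of filtered bundles is parallel by (3), and the unitary factor in its polar decomposition is a gauge equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On a K\"ahler surface, anti-self-dual unitary connections are the Chern connections of hermitian holomorphic bundles with $\Lambda F=0$. So the bijection is Theorem \ref{main}. Formula \eqref{energy} follows from Proposition \ref{curv} and uniqueness. The decay follows from Proposition \ref{hol}, since the distance is comparable to $t^{3/4}$.
\end{proof}

\section{Discussion}\label{s:disc}

\subsection{Examples}
Both the masses and the non-polystable graded pieces occur.

\begin{example}
Let $\Xb=\mathbb P^1\times\mathbb P^1$, let $D$ be a smooth anticanonical curve, and let $\omega$ be the Tian-Yau metric with $[\omega_0]=0$. Put $L=\mathcal O(1,-1)$. As observed in \cite[Section 5]{Z}, there is a non-split extension
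\[
0\to L\to\Eb\to L^{-1}\to0
\]
which splits on $D$, because $h^1(\Xb,L^2)=3$ and $h^1(D,L^2)\leq1$. This bundle is not $c_1(D)$-stable, so it has no solution in the class of metrics considered there.

Choose a splitting on $D$. For $c>0$, give the subbundle $L^{-1}|_D$ the weight $(0,-c)$ and the quotient the weight $(0,c)$. A saturated line subsheaf with $\deg_1=0$ must be $L$. Otherwise it would map isomorphically to $L^{-1}$, since $D$ is ample, and split the extension. As $c(L)=c>0$, we have $\deg_2L<0$. So the filtered bundle is stable for every $c>0$. We obtain a one-parameter family of pairwise inequivalent irreducible $SU(2)$ instantons of energy $16\pi^2$ on the same holomorphic bundle.
\end{example}

\begin{example}
The tangent bundle of a Tian-Yau manifold is an instanton. By \eqref{model} its filtered bundle is $T_{\Xb}(-\log D)$, with all weights zero. This is therefore polystable. Its restriction to $D$ is the Atiyah extension of $T_D$ by $\mathcal O_D$ associated with $N_D$, which does not split. So the restriction is not polystable.
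\end{example}

\subsection{Limits of instantons on K3 surfaces}
Tian-Yau surfaces arise as rescaled pointed limits of collapsing hyperk\"ahler metrics on the K3 manifold \cite{HSVZ1}. Zhang \cite[Section 6.2]{Z} suggested that his connections should model the limits of HYM connections along such sequences. Anti-self-dual connections on a fixed bundle have fixed energy. By Uhlenbeck's compactness and removable singularity theorems, they subconverge, away from finitely many points of the limit, to a finite energy instanton. Thus every such limit is algebraic and appears in Corollary \ref{cor}. We do not determine which filtered bundles occur as limits.

\subsection{The hypothesis in higher dimensions}
For $n\geq3$ we have assumed a pointwise curvature bound, and Theorem \ref{main} identifies it with the local freeness of the stable factors on $D$. The analogous energy condition is $\int_{X_R}|F|^2=O(R^{n-2})$. We expect it to correspond to filtered reflexive sheaves with semistable graded pieces. That case allows bubbling at infinity and is not treated here.

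\end{document}
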